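# Smooth actions of higher-rank non-archimedean lattices are isometric

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be a lattice in a simple algebraic group of rank at least two over a non-archimedean local field. We prove that every $C^\infty$ action of Γ on a closed manifold preserves a smooth Riemannian metric. The dimension is arbitrary, and no invariant measure is assumed. In positive characteristic every such action has finite image. It follows that there is a nontrivial finitely presented torsion-free group with no nontrivial smooth action on any closed manifold.

## 1. Results

Throughout, $M$ is a closed connected smooth manifold, an *action* is a homomorphism to $\mathrm{Diff}^\infty(M)$, and $F$ is a non-archimedean local field.

Brown, Fisher and Hurtado [BFH] proved that cocompact lattices in higher-rank real Lie groups act isometrically on manifolds of small dimension. They showed that derivatives grow subexponentially, and then applied strong property (T). Over $\mathbb R$ a dimension bound is necessary, because of the actions on flag manifolds. We show that over $F$ none is needed.

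**Theorem A.** *Let $\mathbf G$ be a connected almost $F$-simple group of $F$-rank at least 2, and let Γ be a lattice in $\mathbf G(F)$. Every action $\alpha:\Gamma\to\mathrm{Diff}^\infty(M)$ preserves a smooth Riemannian metric. Moreover, $\alpha(\Gamma)$ is finite if $\operatorname{char}F>0$, or if $\operatorname{char}F=0$ and $\dim M<d(\mathbf G)$.*

Here $d(\mathbf G)$ is the least positive dimension of a homogeneous space of the compact simple Lie group of the same absolute type as $\mathbf G$. For example, $d(\mathrm{SL}_3)=4$. This is sharp, since lattices in $\mathrm{SL}_3(\mathbb Q_p)$ have infinite isometric actions on $\mathbb{CP}^2$.

**Corollary B.** *Let Γ be a lattice in a finite product of isotropic, simply connected, almost simple groups over non-archimedean local fields. Suppose that all factors have rank at least 2, or that Γ is irreducible and one factor has rank at least 2. Then every action of Γ on $M$ preserves a smooth Riemannian metric.*

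**Corollary C.** *There is a nontrivial finitely presented torsion-free group all of whose $C^\infty$ actions on closed manifolds are trivial.*

### Previous results

- Gonen Cohen [GC] adapted [BFH] to $p$-adic lattices. He proved that $C^1$ actions are finite when $\dim M$ is less than the rank, or equal to it if a volume is preserved. He asked whether non-isometric actions exist in any dimension, and whether infinite actions exist below dimension $d(\mathbf G)$.
- In dimension one, actions of $p$-adic lattices by homeomorphisms are covered by the method of Deroin and Hurtado; see [WM].
- Volume-preserving actions have discrete spectrum, by cocycle superrigidity and a theorem of Zimmer. See [FS, §2], which includes positive characteristic.
- The recent preprint [PT, Theorem 1.8] treats higher-rank $p$-adic lattices, in characteristic zero, using property (T) and cocycle superrigidity. I have seen only excerpts of it. They indicate that it concerns volume-preserving actions.
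- Fisher and Silberman [FS] constructed torsion-free groups with no *volume-preserving* smooth actions. Their examples with no actions at all rely on torsion. In [FS, §4.2] they asked for a finitely generated, or finitely presented, torsion-free group with no nontrivial action by diffeomorphisms on a compact manifold.

Theorem A needs no bound on the dimension, no invariant volume, and no restriction on the characteristic. For $C^\infty$ actions, it answers both questions of Gonen Cohen for higher-rank simple groups, and Corollary C answers the question of Fisher and Silberman. The proof uses jets of high order, so it does not settle the $C^1$ or $C^0$ versions of these questions.

### Method

As in [BFH], exponential growth of derivatives produces a measure with a nonzero Lyapunov exponent, and averaging over centralizers makes this measure more invariant (§3). At this point [BFH] and [GC] use the smallness of $\dim M$. We replace that step by three others.

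1. An entropy count produces many pairs of typical points that are asymptotic under a two-parameter semigroup (§5). This is a substitute for the coarse Abramov–Rokhlin formula of [BRW], and it uses ideas of [LY] and [Mañ].
2. Suitable root groups preserve this asymptotic relation, because $\mathrm{GL}_N(\mathbb R)$ has no small subgroups (§6). The finite-dimensional space of invariant sections used here comes from Margulis's proof of superrigidity.
3. A commutator relation and the Hopf argument carry invariance from each root group to the next (§7). The use of commutators is inspired by the high-entropy method of [EK].

## 2. Reduction to a growth estimate

The main work is the following theorem. Here $|\gamma|$ denotes word length.

**Theorem D.** *Let $\mathbf G$ be simply connected and absolutely almost simple, of $F$-rank at least 2. Let $\Gamma<\mathbf G(F)$ be a cocompact lattice and α an action of Γ on $M$. For every $\varepsilon>0$ there is $C_\varepsilon$ such that*
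$$\sup_M\|D\alpha(\gamma)\|\le C_\varepsilon e^{\varepsilon|\gamma|}\qquad(\gamma\in\Gamma).$$

To deduce the results of §1, we use the following published theorems.

**(i)** A lattice as in Theorem D has strong property (T) [La, Li], in the form with probability measures used in [BFH, §7.1]. A $C^\infty$ action of such a group that satisfies the estimate of Theorem D preserves a $C^\infty$ Riemannian metric [BFH, Theorem 2.4 and §7.3].

**(ii)** An infinite normal subgroup of an irreducible higher-rank lattice has finite index [Mar].

**(iii)** Let $\mathbf G$ be as in Theorem D. Suppose a lattice in $\mathbf G(F)$ has a homomorphism with Zariski dense image in a complex simple adjoint group $H$. Then $\operatorname{char}F=0$, and $H$ has the absolute type of $\mathbf G$. This is a consequence of arithmeticity and superrigidity [Mar, Chapters VIII–IX], [V].

**(iv)** For fixed $M$ and a prime $p$, the groups $(\mathbb Z/p)^m$ that act faithfully on $M$ have bounded rank $m$ [MS].

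*Proof of Theorem A.* It suffices to treat a finite-index subgroup. The simply connected cover of $\mathbf G$ has closed cocompact image in $\mathbf G(F)$, with abelian quotient [Mar, I.2.3]. By property (T), Γ has finite abelianization. So we may assume that $\mathbf G$ is simply connected. By restriction of scalars, we may also assume that it is absolutely almost simple.

Suppose Γ is cocompact. Theorem D and (i) give an invariant metric, so the closure of $\alpha(\Gamma)$ is a compact Lie group. If this group is infinite, then by property (T) its identity component has a simple factor. That factor has an orbit of positive dimension. By (iii), $\operatorname{char}F=0$ and $\dim M\ge d(\mathbf G)$.

If Γ is not cocompact, a standard torsion argument applies (compare [FS, §4.1]). Let $K$ be a compact open pro-$p$ subgroup, chosen torsion-free if $\operatorname{char}F=0$. The covolume of Γ is a sum of infinitely many terms $\mathrm{vol}(K)/|K\cap g\Gamma g^{-1}|$. So these finite $p$-groups have unbounded order, and $\operatorname{char}F=p$.

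These groups are unipotent, so they have bounded exponent. A maximal normal abelian subgroup of a finite $p$-group is self-centralizing. Hence they contain abelian subgroups of unbounded order, and therefore of unbounded rank. By (iv), $\ker\alpha$ is infinite, and by (ii) it has finite index. ∎

*Proof of Corollary B.* First let Γ be irreducible in $G_1\times G'$, where $G_1$ is a factor of rank at least 2. As in [GC], put $\Gamma_1=\Gamma\cap(G_1\times K')$ for a small compact open subgroup $K'<G'$. This group is isomorphic to a lattice in $G_1$, and Γ commensurates it.

By Theorem A, the closure of $\alpha(\Gamma_1)$ is a compact Lie group. Its identity component $L$ depends only on the commensurability class of $\Gamma_1$, so $\alpha(\Gamma)$ normalizes $L$. Thus $\alpha^{-1}(L)$ is an infinite normal subgroup of Γ. It has finite index by (ii), and so Γ preserves a metric.

A general lattice is virtually a product of irreducible ones. Their images have commuting compact closures, and we average a metric over each in turn. ∎

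*Proof of Corollary C.* There is a cocompact lattice Γ in $\mathrm{SL}_3(\mathbb F_p((t)))$ [BH]. It is finitely presented and residually finite, and it has finitely many conjugacy classes of torsion elements. So we may take it to be torsion-free.

Let $\gamma_1,\dots,\gamma_m$ be nontrivial generators. Let $Q_1,\dots,Q_m$ be copies of a finitely presented torsion-free simple group [BM]. Amalgamate each $Q_j$ to Γ by identifying an infinite cyclic subgroup of $Q_j$ with $\langle\gamma_j\rangle$. The resulting group is finitely presented and torsion-free, and it contains Γ.

In any action of this group, Γ has finite image. So the kernel meets every $Q_j$ nontrivially. It therefore contains every $Q_j$, and hence every $\gamma_j$. ∎

The rest of the paper proves Theorem D. We write $G=\mathbf G(F)$ and **assume that the estimate of Theorem D fails**.

## 3. Root groups and averaging

### Root groups

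Let $\mathbf S$ be a maximal split torus and ϖ a uniformizer. Put
$$A=\{\xi(\varpi):\xi\text{ a cocharacter of }\mathbf S\}\cong\mathbb Z^{\operatorname{rank}_F\mathbf G}.$$
For $c=\xi(\varpi)$ and a root β, write $\beta(c)=\langle\beta,\xi\rangle$. We use only non-divisible roots, and the root group $U_\beta$ includes that of $2\beta$. Conjugation by $c$ contracts, centralizes or expands $U_\beta$ according as $\beta(c)$ is positive, zero or negative.

Take two simple roots that are adjacent in the Dynkin diagram. The roots in their span form a cycle $(\beta_i)_{i\in\mathbb Z/2n}$ with $n\in\{3,4,6\}$. We number it so that $\beta_1,\beta_n$ are the given simple roots and $\beta_{i+n}=-\beta_i$. Put $U_i=U_{\beta_i}$. Choose $a_i\in A$ with
$$\beta_i(a_i)=0,\qquad\beta_j(a_i)>0\quad(i<j<i+n).$$

We use two standard facts, valid in every characteristic [BT, §6.1].

- For $i<j<i+n$, we have $[U_i,U_j]\subset U_{i+1}\cdots U_{j-1}$.
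- Every $z\in U_i\setminus\{1\}$ has the form $z'wz''$, where $z',z''\in U_{i+n}$ and $w$ normalizes $\mathbf S$ and induces the reflection in $\beta_i$.

The map $\varphi(u)=wuw^{-1}$ is an isomorphism of topological groups from $U_{i+n-1}$ onto $U_{i+1}$. Since $z''$ centralizes $U_{i+n-1}$, we obtain
$$zuz^{-1}\in\varphi(u)\,U_{i+2}\cdots U_{i+n-1}\qquad(u\in U_{i+n-1}).\tag{1}$$

### The suspension

Identify $B=G/\Gamma$ with a compact open fundamental domain containing 1. This gives a locally constant cocycle $\kappa:G\times B\to\Gamma$. The group $G$ acts continuously on $X=B\times M$ by
$$g(\omega,m)=(g\omega,\alpha(\kappa(g,\omega))m).$$
Let $p:X\to M$ be the projection. A *fibre* is a set $\{\omega\}\times M$. Derivatives and Lyapunov exponents always refer to the fibre direction.

The fundamental domain is left-invariant under some compact open subgroup $K_0$. So $K_0$ acts freely on $B$ and does not change $p$.

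For $c\in A$, put $\mu^c_x=\lim_N\frac1N\sum_{t<N}\delta_{c^tx}$ when the limit exists. Forward asymptotic points have the same limit. If $g$ commutes with $c$, then $\mu^c_{gx}=g_*\mu^c_x$.

If μ is a $c$-invariant probability measure, the $\mu^c_x$ are its ergodic components, both for $c$ and for $c^{-1}$. This gives the Mautner phenomenon:

**(M)** If $g$ preserves μ and is contracted by $c$ or by $c^{-1}$, then $\mu^c_{gx}=\mu^c_x$ almost everywhere. Hence $g$ preserves almost every $\mu^c_x$.

### Averaging

An ergodic $A$-invariant probability measure has Lyapunov exponents $\chi\in\mathrm{Hom}(A,\mathbb R)$. The corresponding Oseledets splitting $\bigoplus E^\chi$ is $A$-invariant.

**Proposition 1.** *There are an ergodic $A$-invariant probability measure μ on $X$ and a cycle $(\beta_i)$ as above with the following properties.*

1. *μ projects to Haar measure on $B$.*
2. *$U_1,\dots,U_{n-1}$ preserve μ.*
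3. *Either $U_n$ preserves μ, or all exponents vanish on $\ker\beta_n$.*
4. *Some exponent is nonzero on the coroot of $\beta_n$.*

*Proof.* The function $\psi(g,x)=\log\max(\|D_xg\|,\|(D_xg)^{-1}\|)$ is a continuous subadditive cocycle. For a $c$-invariant probability measure ν, put
$$L_\nu(c)=\inf_N\frac1N\int\psi(c^N,x)\,d\nu=\lim_N\frac1N\int\psi(c^N,x)\,d\nu.$$
This is affine and upper semicontinuous in ν. It does not change when ν is translated by an element that commutes with $c$. If ν is $A$-invariant and ergodic, then $L_\nu(c)=\max_\chi|\chi(c)|$.

By the Cartan decomposition, each $\gamma\in\Gamma$ is $g_1cg_2$, where $g_1,g_2$ lie in a fixed compact set and $c\in A$ has length $O(|\gamma|+1)$. Since the estimate of Theorem D fails, $\sup_x\psi(c^N,x)$ grows linearly for some element $c$ of a basis of $A$.

Take a limit ν of the empirical measures of orbit segments that realize these suprema. By subadditivity, $L_\nu(c)>0$; compare [BFH, §5]. Averaging over $A$ gives an $A$-invariant measure with $L\not\equiv0$.

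For Weyl chambers $\mathfrak c,\mathfrak c'$, let $V(\mathfrak c,\mathfrak c')$ be the group generated by the $U_\beta$ with β positive on both. It is trivial for opposite chambers. Choose $\mathfrak c,\mathfrak c'$ at minimal gallery distance such that, with $V=V(\mathfrak c,\mathfrak c')$, some $AV$-invariant μ has $L_\mu\not\equiv0$. We may take μ to be $AV$-ergodic. It is then $A$-ergodic, by (M).

Suppose $\mathfrak c\ne\mathfrak c'$. Let a minimal gallery from $\mathfrak c$ to $\mathfrak c'$ first cross the wall $\ker\beta$, into a chamber $\mathfrak c_1$ on which $\beta>0$. Then $U_\beta$ normalizes $V$, and $U_\beta V=V(\mathfrak c_1,\mathfrak c')$.

We claim that $L_\mu$ vanishes on $\ker\beta$. Suppose instead that $L_\mu(c)>0$ with $\beta(c)=0$. Consider the probability measures ν that are invariant under $c$ and $V$ and satisfy $L_\nu(c)\ge L_\mu(c)$. They form a nonempty compact convex set, preserved by the amenable group $AU_\beta$. A fixed point contradicts minimality, which proves the claim.

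The same argument applies to the last wall of the gallery. A minimal gallery crosses no wall twice, and $L_\mu$ cannot vanish on two distinct walls. So $\mathfrak c$ and $\mathfrak c'$ are equal or adjacent.

If they are adjacent, let $\beta_n$ be the simple root of $\mathfrak c$ that separates them. If they are equal, let $\beta_n$ be a simple root on whose coroot some exponent is nonzero. In both cases let $\beta_1$ be an adjacent simple root. Then properties 2–4 hold.

It remains to prove property 1. The group $V$ is the unipotent radical of a proper parabolic subgroup, so it is the expanded horospherical subgroup of some $c\in A$. Let $f$ be a locally constant function on $B$. Take a small compact open subgroup with an Iwahori factorization $Q_0V_0$, where $V_0\subset V$ and $Q_0$ lies in the opposite parabolic.

If this subgroup is small enough, then $f$ is invariant under $c^tQ_0c^{-t}$ for every $t\ge0$. With normalized Haar measures,
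$$\int_{V_0}f(c^tv\omega)\,dv=\int_{Q_0V_0}f(c^tg\omega)\,dg\longrightarrow\int_Bf\,d\mathrm{Haar},$$
because $c$ is mixing on $B$ [HM]. Integrating this against the projection of μ gives property 1. ∎

We fix μ and the cycle $(\beta_i)$ from now on.

## 4. Local stable sets

In §§4–6 we fix an index $i$ and put $U=U_{i+n-1}$. Both $a_i$ and $a_{i+1}$ contract $U$. Choose positive powers $a$ of $a_{i+1}$ and $b$ of $a_i$ with $\beta_{i+n-1}(a)=\beta_{i+n-1}(b)$. Then $a$ and $b$ induce the same automorphism of $U$.

Put $O_0=U\cap K_0$. After passing to a common power of $a$ and $b$, the groups
$$O_k=a^kO_0a^{-k}=b^kO_0b^{-k}\qquad(k\in\mathbb Z)$$
are strictly decreasing. Their union is $U$ and their intersection is trivial. Put $q=[O_0:O_1]$.

Fix $0<\lambda<1$ so that every negative number among the $\chi(a),\chi(b)$ is less than $-2\lambda$. Fix $R$ larger than $2+e^{1+|\chi(c)|}$ for all χ and all $c\in\{a,b\}$.

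Embed $M$ in a Euclidean space and give it the induced metric. Write $d(x,y)=d_M(p(x),p(y))$. Let $\Delta(x,y)\in T_{p(x)}M$ be a shortest vector whose exponential is $p(y)$.

Let $0<\varepsilon<\lambda/100$. The standard construction of Lyapunov charts for $\mathbb Z^d$-cocycles [BRW] gives measurable norms $|\cdot|_x$ on $T_{p(x)}M$ and a measurable function $\ell\ge1$. They are defined on an invariant conull set and satisfy the following, for $c\in\{a^{\pm1},b^{\pm1}\}$.

- $\|v\|\le|v|_x\le\ell(x)\|v\|$, and $\ell(cx)\le e^\varepsilon\ell(x)$.
- $|v|_x$ is the maximum of the norms of the Oseledets components of $v$.
- $e^{\chi(c)-\varepsilon}|v|_x\le|D_xc\,v|_{cx}\le e^{\chi(c)+\varepsilon}|v|_x$ for $v\in E^\chi$.
- The ball $|v|_x\le R^2$ lies within half the injectivity radius. On the ball $|v|_x\le R$, the map $\exp^{-1}\circ\,c\circ\exp-D_xc$ is $\varepsilon^2$-Lipschitz.

The last property is obtained by multiplying the usual Lyapunov norm by a large multiple of its comparison function. In particular, $c$ is $R$-Lipschitz in these charts.

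For $y$ in the fibre of $x$, put $\rho(x,y)=|\Delta(x,y)|_x$. Fix $c\in\{a,b\}$ and write $\rho_t=\rho(c^tx,c^ty)$. Split vectors as $v=v^s+v^{cu}$, according to whether $\chi(c)<0$ or $\chi(c)\ge0$.

If $\rho_0\le R$, the chart estimates give
$$|\Delta(cx,cy)^s|\le e^{-\lambda}\rho_0,\qquad|\Delta(cx,cy)^{cu}|\ge e^{-\varepsilon}|\Delta(x,y)^{cu}|-\varepsilon^2\rho_0.$$
So once the $cu$-component is at least as large as the $s$-component, it remains so while the orbit stays in the charts, and then $\rho_{t+1}\ge e^{-2\varepsilon}\rho_t$. It follows that if $\rho_0,\dots,\rho_j\le R$, then
$$\rho_t\le\max\big(e^{-\lambda t}\rho_0,\ e^{2\varepsilon(j-t)}\rho_j\big)\qquad(0\le t\le j).\tag{2}$$

Define the following subsets of the fibre of $x$:
$$W^c(x)=\{y:\rho(c^tx,c^ty)\le e^{-\lambda t}\text{ for all }t\ge0\},$$
$$W(x)=\Big\{y:\sup_{s,t\ge0}e^{\lambda(s+t)}d(a^sb^tx,a^sb^ty)<\infty\Big\}.$$
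The set $W^c(x)$ is closed. The family $W(x)$ is $\langle a,b\rangle$-equivariant and does not depend on ε.

**Lemma 2.**

- **(a)** *If $\rho_t\le R$ for all $t\ge0$ and $\rho_t=O(e^{-3\varepsilon t})$, then $\rho_t\le e^{-\lambda t}\rho_0$ and $\rho_0=|\Delta(x,y)^s|$.*
- **(b)** *If $y\in W^a(x)$, $g=b^{\pm1}$ and $\rho(gx,gy)\le1$, then $gy\in W^a(gx)$.*
- **(c)** *Every vector $v=v^s$ with $|v|_x\le1$ equals $\Delta(x,y)^s$ for some $y\in W^c(x)$.*
- **(d)** *$W^a(x)\cap W^b(x)\subset W(x)$. If $y\in W(x)$, then $b^ty\in W^a(b^tx)$ for all large $t$.*

*Proof.* In (a), the $cu$-component can never dominate unless $y=x$. For (b), commutativity gives $\rho(a^tgx,a^tgy)\le Re^{-\lambda t}$, so (a) applies. Part (c) is the Hadamard–Perron stable manifold theorem in these charts.

The first statement of (d) follows from (b) and (a). For the second, note that $\rho(a^sb^tx,a^sb^ty)=O(e^{-(\lambda-\varepsilon)(s+t)})$, and apply (a). ∎

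## 5. Asymptotic pairs of typical points

**Proposition 3.** *Let $Y\subset X$ be a conull Borel set. For almost every $x$, the set*
$$\Omega(x)=\{u\in U:\ uW(x)\cap Y\ne\emptyset\}$$
*generates a dense subgroup of $U$.*

### Notation

Let $\mathcal B_k$ be the σ-algebra on $X$ that records the $O_k$-orbit of the base point. Put $\mathcal B_\infty=\bigvee_k\mathcal B_k$. Then $a\mathcal B_k=b\mathcal B_k=\mathcal B_{k+1}$.

For $k\ge0$, the algebra $\mathcal B_{k+1}$ is generated by $\mathcal B_k$ and a partition into $q$ sets. Since μ projects to Haar measure,
$$H(\mathcal B_{k+1}\mid\mathcal B_k)=\log q.$$

Call $x$ and $y$ *parallel* if their base points lie in one $O_0$-orbit. In that case write $y=uy'$, with $u\in O_0$ and $y'$ in the fibre of $x$. Then $p(a^sb^ty)=p(a^sb^ty')$ for all $s,t\ge0$.

Put $\sigma=\lambda/2$. For each integer $t\ge0$, choose a cubical grid of side $e^{-\sigma t}$ in the ambient Euclidean space. By averaging over translations, we can arrange that its walls are $p_*\mu$-null and that their $e^{-\lambda t}$-neighbourhood has measure $O(e^{-\sigma t})$.

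Let $\mathcal D_t$ be the resulting partition of $X$. Its atoms have $d$-diameter at most $Ce^{-\sigma t}$, and $\log\#\mathcal D_t\le C(1+t)$. For $c\in\{a,b\}$, put
$$\mathcal S_c=\bigvee_{t\ge0}c^{-t}\mathcal D_t.$$
These algebras do not depend on ε. They have the following two properties.

**(S1)** For almost every $x$ there is $r_c(x)>0$ such that, if $d(c^tx,c^ty)\le r_c(x)e^{-\lambda t}$ for all $t\ge0$, then $y$ lies in the $\mathcal S_c$-atom of $x$.

This follows from the Borel–Cantelli lemma.

**(S2)** There is a constant $K$, independent of ε, with the following property. If $m\ge K(1+\log\ell(x))$, and $y$ lies both in the fibre of $x$ and in its $(\mathcal S_c\vee\mathcal D_m)$-atom, then $y\in W^c(x)$.

Indeed, $\rho_t\le C\ell(x)e^{-\sigma t/2}$, which is at most 1 for $t\ge t_0$, where $t_0=O(1+\log\ell(x))$. For large $K$ we also have $\rho_0\le C\ell(x)e^{-\sigma m}\le R^{-t_0}$. So $\rho_t\le1$ for all $t$, and Lemma 2(a) applies.

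### The entropy estimate

**Lemma 4.** $H(\mathcal B_{k+1}\mid\mathcal B_k\vee\mathcal S_a\vee\mathcal S_b)\to\log q$ *as* $k\to\infty$.

*Proof.* We run the same argument twice, with the following data.

| Case | $T$ | $\mathcal S$ | $\mathcal S^+$ | $\Sigma$ |
|---|---|---|---|---|
| I | $a$ | trivial | $\mathcal S_a$ | $\{a^s:s\ge0\}$ |
| II | $b$ | $\mathcal S_a$ | $\mathcal S_a\vee\mathcal S_b$ | $\{a^sb^t:s,t\ge0\}$ |

Write $|a^sb^t|=s+t$. In each case we assume
$$H(\mathcal B_{k+1}\mid\mathcal B_k\vee\mathcal S)\to\log q\tag{3}$$
and prove the same statement for $\mathcal S^+$. Assumption (3) holds in Case I. The conclusion of Case I is assumption (3) for Case II.

*Step 1: a Mañé partition.* The map $T$ is aperiodic, since it is mixing on $B$. So there is a Borel set Λ that meets almost every $T$-orbit and satisfies $\int_\Lambda\log\ell\,d\mu<\infty$. To construct it, consider the invariant set on which $\lfloor\inf_t\ell(T^tx)\rfloor=h$. The marker lemma gives a subset of $\{\ell<h+1\}$, of measure less than $2^{-h}$, that meets almost every orbit in this set. Take the union over $h$.

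For $x\in\Lambda$, let $\tau(x)$ be the sum of the forward and backward return times to Λ. Let $m(x)\ge0$ be the least integer with $C\ell(x)e^{-\sigma m(x)}\le R^{-\tau(x)}$. By Kac's lemma, $m(x)$ is integrable on Λ.

Let $\mathcal P$ be the partition that has $X\setminus\Lambda$ as one atom, and on Λ records $m(x)$ and the $\mathcal D_{m(x)}$-atom of $x$. Since $m(x)$ is integrable, $H(\mathcal P)<\infty$. Since $T^{\pm1}$ is $R$-Lipschitz in charts, we have:

**(P)** Suppose $x,y$ are parallel, $\mathcal P(T^tx)=\mathcal P(T^ty)$ for $1\le t\le j$, and $T^tx\in\Lambda$ for at least one such $t$. Then $\rho(T^tx,T^ty')\le1$ for $1\le t\le j$.

Restrict to an invariant conull Borel set on which all these objects are defined and every orbit visits Λ infinitely often in both directions. Write $x\sim y$ if

- $x$ and $y$ are parallel,
- $\mathcal P(T^tx)=\mathcal P(T^ty)$ for all $t\ge1$, and
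- $\sup_{c\in\Sigma}e^{\lambda|c|}d(cx,cy)<\infty$.

This is a Borel equivalence relation. Let $\mathcal G$ be the σ-algebra of μ-measurable unions of its classes. It contains $\mathcal B_0$, and it contains $T^{-t}\mathcal P$ for all $t\ge1$.

*Step 2: for large $j$, the algebra $T^{-j}\mathcal S^+$ is almost contained in $\mathcal G$.* Let $x\sim y$. By (P) and Lemma 2(a), $Ty'\in W^T(Tx)$. In Case II, Lemma 2(d) gives $T^ty'\in W^a(T^tx)$ for large $t$. By (P) and Lemma 2(b), this then holds for all $t\ge1$. So in both cases
$$d(cTx,cTy)\le e^{-\lambda|c|}\qquad(c\in\Sigma).$$

Let $E_j$ be the set of $x$ whose whole class lies in one atom of $T^{-j}\mathcal S^+$. This set is coanalytic and is a union of classes, so $E_j\in\mathcal G$. By (S1), it contains $x$ whenever $r_a(T^jx)$ and $r_b(T^jx)$ are at least $e^{-\lambda(j-1)}$. Hence $\mu(E_j)\to1$.

The algebras $\mathcal G$ and $\mathcal G\vee T^{-j}\mathcal S^+$ agree on $E_j$. Let $\mathcal C$ be any σ-algebra and $\mathcal Q$ any partition of finite entropy. With $I$ denoting the conditional information function, we get
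$$H(\mathcal Q\mid\mathcal C\vee\mathcal G\vee T^{-j}\mathcal S^+)\ge H(\mathcal Q\mid\mathcal C\vee\mathcal G)-\int_{X\setminus E_j}I(\mathcal Q\mid\mathcal C\vee\mathcal G)\,d\mu.\tag{4}$$
The last integral tends to 0 as $j\to\infty$. If $\mathcal Q$ has $q$ atoms, the integral is at most $\mu(X\setminus E_j)\log q$.

*Step 3: approximating $\mathcal G$.* Put $K'=2K+4/\sigma$ and
$$\mathcal G_{j,m}=\mathcal B_0\vee\bigvee_{t=1}^jT^{-t}\mathcal P\vee T^{-j}(\mathcal S\vee\mathcal D_m).$$
We claim that for each $E\in\mathcal G$,
$$\inf_{E'\in\mathcal G_{j,m}}\mu(E\triangle E')\to0\quad\text{as }j\to\infty,\text{ uniformly in }m\ge K'\varepsilon j.\tag{5}$$

By Lusin's theorem, choose compact sets $C_1\subset E$ and $C_2\subset X\setminus E$ whose union has measure close to 1 and has the following properties. On $C_1\cup C_2$, each map $x\mapsto\mathcal P(T^tx)$ is continuous, and both ℓ and the first positive entrance time to Λ are bounded. It suffices to show that, for large $j$ and all $m\ge K'\varepsilon j$, no atom of $\mathcal G_{j,m}$ meets both $C_1$ and $C_2$.

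Suppose that $x\in C_1$ and $y\in C_2$ lie in one atom, with $j$ large. Put $\rho_t=\rho(T^tx,T^ty')$. By (P), $\rho_t\le1$ for $1\le t\le j$. Since $\ell(T^jx)=O(e^{\varepsilon j})$, we have $\rho_j=O(e^{\varepsilon j-\sigma m})=O(e^{-3\varepsilon j})$. So (2) gives
$$\rho_t\le\max\big(e^{-\lambda(t-1)},\,O(e^{-\varepsilon j})\big)\qquad(1\le t\le j).$$
In Case II, (S2) also gives $T^jy'\in W^a(T^jx)$. By Lemma 2(b) and (a),
$$d(a^sT^tx,a^sT^ty)\le e^{-\lambda s}\rho_t\qquad(s\ge0,\ 1\le t\le j).$$

If such pairs existed for arbitrarily large $j$, a limit pair $(x,y)\in C_1\times C_2$ would satisfy $x\sim y$. This is impossible, because $E$ is a union of classes. So (5) holds.

*Step 4: the count.* Fix $k\ge0$. Put $\mathcal P_j=\bigvee_{t=0}^{j-1}T^t\mathcal P$ and
$$\Theta_N=H(\mathcal B_{k+N}\vee\mathcal P_N\mid\mathcal B_k\vee\mathcal S).$$

For a lower bound, apply the chain rule and translate the $j$th term by $T^{-j}$. Then use (3) and (4):
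$$\begin{aligned}\Theta_N&\ge H(\mathcal B_{k+N}\mid\mathcal B_k\vee\mathcal S)+\sum_{j<N}H(T^j\mathcal P\mid\mathcal B_\infty\vee\mathcal S\vee\mathcal P_j)\\&\ge N\log q-o(N)+\sum_{j<N}H(\mathcal P\mid\mathcal B_\infty\vee\mathcal G\vee T^{-j}\mathcal S^+)\\&\ge N\big(\log q+H(\mathcal P\mid\mathcal B_\infty\vee\mathcal G)\big)-o(N).\end{aligned}$$

For an upper bound, take $m=\lceil K'\varepsilon N\rceil$ and use (5):
$$\begin{aligned}\Theta_N&\le H(\mathcal D_m)+\sum_{j<N}H(\mathcal B_{k+j+1}\vee T^j\mathcal P\mid\mathcal B_{k+j}\vee\mathcal P_j\vee\mathcal S\vee\mathcal D_m)\\&=H(\mathcal D_m)+\sum_{j<N}H(\mathcal B_{k+1}\vee\mathcal P\mid\mathcal B_k\vee\mathcal G_{j,m})\\&\le C'\varepsilon N+N\,H(\mathcal B_{k+1}\vee\mathcal P\mid\mathcal B_k\vee\mathcal G)+o(N).\end{aligned}$$
Here $C'$ is independent of ε. In the last line, we approximate $\mathcal G$ by a finite subalgebra and apply (5) to its atoms.

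Comparing the two bounds gives
$$H(\mathcal B_{k+1}\mid\mathcal B_k\vee\mathcal G)\ge\log q-C'\varepsilon-\big[H(\mathcal P\mid\mathcal B_{k+1}\vee\mathcal G)-H(\mathcal P\mid\mathcal B_\infty\vee\mathcal G)\big].$$
The bracket tends to 0 as $k\to\infty$, by martingale convergence.

Finally, (4) gives
$$\begin{aligned}H(\mathcal B_{k+j+1}\mid\mathcal B_{k+j}\vee\mathcal S^+)&=H(\mathcal B_{k+1}\mid\mathcal B_k\vee T^{-j}\mathcal S^+)\\&\ge H(\mathcal B_{k+1}\mid\mathcal B_k\vee\mathcal G)-\mu(X\setminus E_j)\log q.\end{aligned}$$
Let $k\to\infty$, then $j\to\infty$, and then $\varepsilon\to0$. Since $\mathcal S^+$ does not depend on ε, this proves (3) for $\mathcal S^+$. ∎

*Proof of Proposition 3.* After shrinking $Y$, we may assume it is $a$-invariant. Let $X_k$ be the analytic set of points $x$ such that $\Omega(x)$ meets every coset $O_{k+1}u\subset O_k$. We have $aX_k=X_{k+1}$, so $\mu(X_k)$ does not depend on $k\in\mathbb Z$.

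Fix ε and $m$, and put $\mathcal F_k=\mathcal B_k\vee\mathcal S_a\vee\mathcal S_b\vee\mathcal D_m$. By the chain rule, conditioning on $\mathcal D_m$ lowers the entropies in Lemma 4 by amounts whose sum over $k\ge0$ is at most $H(\mathcal D_m)$. Hence $H(\mathcal B_{k+1}\mid\mathcal F_k)\to\log q$.

So, with probability tending to 1, the conditional measure on the $\mathcal F_k$-atom of $x$ gives positive mass to each of the $q$ possible atoms of $\mathcal B_{k+1}$. This conditional measure is carried by $Y$.

Suppose that $m\ge K(1+\log\ell(x))$. By (S2) and Lemma 2(d), every point of the $\mathcal F_k$-atom of $x$ has the form $uy'$, with $u\in O_k$ and $y'\in W(x)$. It follows that
$$\mu(X_0)\ge\mu\{x:m\ge K(1+\log\ell(x))\}.$$
Letting $m\to\infty$ gives $\mu(X_k)=1$ for every $k$.

For $x\in\bigcap_kX_k$, the closed subgroup $H$ generated by $\Omega(x)$ satisfies $O_k\subset O_{k+1}H$ for all $k$. Therefore $H=U$. ∎

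## 6. Root groups preserve asymptotic pairs

Call the index $i$ *good* if $U_i$ preserves almost every $a_i$-ergodic component of μ. In that case $U_i$ preserves μ.

The next lemma is the step that fails for real Lie groups.

**Lemma 5.** *Let $G$ act continuously and linearly on a finite-dimensional real vector bundle over $X$. If $i$ is good, then every measurable $A$-invariant section $s$ satisfies $z_*s=s$ almost everywhere, for each $z\in U_i$.*

*Proof.* Let ν be a typical $a_i$-ergodic component. Let $\mathcal V_\nu$ be the space of measurable $a_i$-invariant sections, modulo ν-null sets. The coefficients of a minimal pointwise linear relation among such sections, normalized so that one of them is 1, are invariant functions. By ergodicity they are constant. So $\dim\mathcal V_\nu$ is at most the rank of the bundle.

The group $U_i$ commutes with $a_i$ and preserves ν, so it acts on $\mathcal V_\nu$. By Lusin's theorem, this action is continuous for convergence in measure. On a finite-dimensional space, that is the usual topology. Since $\mathrm{GL}(\mathcal V_\nu)$ has no small subgroups, an open subgroup of $U_i$ acts trivially.

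Choose $c\in A$ and a compact open subgroup $Z_0<U_i$ so that the groups $Z_k=c^kZ_0c^{-k}$, $k\in\mathbb Z$, decrease to $\{1\}$ and exhaust $U_i$. Put
$$Y_k=\{x:s(zx)=z\cdot s(x)\text{ for Haar-almost every }z\in Z_k\}.$$
For almost every ν, we have $\nu(Y_k)=1$ when $k$ is large. So $\mu(Y_k)\to1$. The $A$-invariance of $s$ gives $cY_k=Y_{k+1}$ modulo null sets. Hence $\mu(Y_k)=1$ for every $k$.

By Fubini's theorem, the stabilizer of $s$ is a conull subgroup of $U_i$. It is therefore all of $U_i$. ∎

**Proposition 6.** *Suppose $i$ is good, and let $z\in U_i$. For almost every $x$ and every $y\in W(x)$, we have $d(a^tzx,a^tzy)\to0$.*

*Proof.* Fix an integer $r\ge1$ with $(r+1)\lambda>\log R$. Let $J_x$ be the dual of the space of $r$-jets at $p(x)$ of functions that vanish at $p(x)$. The spaces $J_x$ form a bundle as in Lemma 5. Differentiation gives an equivariant injection $\iota:T_{p(x)}M\to J_x$.

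For $y$ near $x$ in its fibre, define $\mathbf e(x,y)\in J_x$ as follows. Its value on the jet of $f$ is the degree-$r$ Taylor polynomial of $f\circ\exp_{p(x)}$, evaluated at $\Delta(x,y)$. Thus $\mathbf e(x,y)$ is a polynomial in $\Delta(x,y)$, with no constant term and with linear part ι. For each fixed $g\in G$, Taylor's theorem gives
$$\|\mathbf e(gx,gy)-g_*\mathbf e(x,y)\|\le C_g\,d(x,y)^{r+1}.\tag{6}$$

Let $\pi_x$ be the Oseledets projection of $J_x$ onto the sum of the spaces on which $a$ has nonnegative exponent. It is an $A$-invariant section of $\mathrm{End}(J)$. By Lemma 5, it commutes with $z_*$.

We use the splitting $v=v^s+v^{cu}$ defined by $a$, so that $\pi\iota v=\iota v^{cu}$. Below, $C(x)$ denotes a finite measurable function, enlarged as needed. Oseledets' theorem gives $\|a_*^{-t}\pi_{a^tx}\|\le C(x)e^{\varepsilon t}$ for $t\ge0$.

*The expression $\pi\mathbf e$ nearly vanishes on $W^a(x)$.* Let $y\in W^a(x)$, and put $\xi_t=a_*^{-t}\pi\mathbf e(a^tx,a^ty)$. By Lemma 2(a), $d(a^tx,a^ty)\le e^{-\lambda t}\rho(x,y)$. So $\xi_t\to0$, and by (6),
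$$\|\xi_{t+1}-\xi_t\|\le C(x)e^{\varepsilon t}\big(e^{-\lambda t}\rho(x,y)\big)^{r+1}.$$
Summing over $t$ gives
$$\|\pi\mathbf e(x,y)\|\le C(x)\,d(x,y)^{r+1}\qquad(y\in W^a(x)).\tag{7}$$

*Conversely, $\pi\mathbf e$ controls the distance to $W^a(x)$.* Let $y$ be any point of the fibre with $d(x,y)\le1/C(x)$. By Lemma 2(c), there is $\hat y\in W^a(x)$ with the same $s$-component as $y$. By Lemma 2(a), $\rho(x,\hat y)\le\rho(x,y)$.

The vector $v=\Delta(x,y)-\Delta(x,\hat y)$ has zero $s$-component. Hence
$$\|\pi\mathbf e(x,y)-\pi\mathbf e(x,\hat y)-\iota v\|\le C(x)\,d(x,y)\|v\|.$$
For small $d(x,y)$, the right side is at most $\frac12\|\iota v\|$. Applying (7) to $\hat y$ and enlarging $C(x)$, we get
$$|\Delta(x,y)-\Delta(x,\hat y)|_x\le C(x)\big(\|\pi\mathbf e(x,y)\|+d(x,y)^{r+1}\big)\tag{8}$$
whenever $d(x,y)\le1/C(x)$.

*Conclusion.* Let $y\in W(x)$. Put $x_t=b^tzx=zb^tx$ and $y_t=b^tzy=zb^ty$. Then $d(x_t,y_t)=O(e^{-\lambda t})$, so there is $t_0$ with $\rho(x_t,y_t)\le\frac12$ for all $t\ge t_0$.

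By Poincaré recurrence, $C(b^jx)$ and $C(x_j)$ stay bounded along a sequence $j\to\infty$. For large $j$ in this sequence, Lemma 2(d) and (7) give $\|\pi\mathbf e(b^jx,b^jy)\|=O(e^{-(r+1)\lambda j})$. Since π commutes with $z_*$, estimate (6) gives the same bound for $\pi\mathbf e(x_j,y_j)$. By (8), there is a point $\hat y_j\in W^a(x_j)$ whose chart distance from $y_j$ is
$$\delta_j=O(e^{-(r+1)\lambda j}).$$

By the choice of $r$, we have $R^j\delta_j\to0$. So for large $j$ and $t_0\le t\le j$, the point $b^{t-j}\hat y_j$ is within chart distance $R^{j-t}\delta_j\le\frac12$ of $y_t$.

Applying Lemma 2(b) repeatedly gives $b^{t_0-j}\hat y_j\in W^a(x_{t_0})$. These points converge to $y_{t_0}$, and $W^a(x_{t_0})$ is closed. Hence $y_{t_0}\in W^a(x_{t_0})$. Since $b^{-t_0}$ is Lipschitz on fibres and commutes with $a$, the proposition follows. ∎

## 7. Going around the cycle

**Proposition 7.** *Suppose $U_i$ preserves μ. Suppose also that $i$ is good, or that all exponents vanish on $a_{i+1}$. Then $i+1$ is good.*

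*Proof.* Put $c=a_{i+1}$ and fix $z\in U_i\setminus\{1\}$. For almost every $x$ and every $y\in W(x)$, the points $zx$ and $zy$ are forward asymptotic under $c$. If $i$ is good, this is Proposition 6. If all exponents vanish on $c$, it holds because $W(x)=\{x\}$, by Lemma 2(d) and (a).

Let $Y$ be the set of points $x$ for which $\mu^c_x$ and $\mu^c_{zx}$ exist and are equal. Since $c^{-1}$ contracts $z$, the set $Y$ is conull by (M).

Take a typical $x\in Y$ and $u\in\Omega(x)$. Choose $y\in W(x)$ with $uy\in Y$. Since $c$ contracts $u$, the points $uy$ and $x$ are forward asymptotic under $c$. Therefore
$$\mu^c_{zuy}=\mu^c_{uy}=\mu^c_x.$$

On the other hand, (1) gives $zuy=\varphi(u)\,v\,zy$ with $v\in U_{i+2}\cdots U_{i+n-1}$. The element $c$ contracts $v$ and commutes with $\varphi(u)$. Also $zy$ is forward asymptotic to $zx$. Therefore
$$\mu^c_{zuy}=\varphi(u)_*\mu^c_{zx}=\varphi(u)_*\mu^c_x.$$

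So the stabilizer of $\mu^c_x$ contains $\varphi(\Omega(x))$. The stabilizer is a closed subgroup, so by Proposition 3 it contains $\varphi(U)=U_{i+1}$. ∎

*Proof of Theorem D.* We first find one good index, using the two alternatives in part 3 of Proposition 1.

- Suppose $U_n$ preserves μ. By (M), the groups $U_1,U_3,\dots,U_n$ preserve almost every $a_2$-ergodic component. By (1), the group they generate contains $U_2$. So 2 is good.
- Suppose all exponents vanish on $\ker\beta_n$. Then $n$ is good, by Proposition 7 with $i=n-1$.

Applying Proposition 7 repeatedly shows that every index in $\mathbb Z/2n$ is good.

Let $c\in A$ correspond to a positive multiple of the coroot of $\beta_n$. Let $s(x)$ be the endomorphism of $T_{p(x)}M$ that acts on each $E^\chi$ as multiplication by $\chi(c)$. This section is $A$-invariant. By Lemma 5, it is invariant under $U_n$ and under $U_{2n}=U_{-\beta_n}$.

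These two groups preserve μ, and the group they generate contains an element $w$ with $wcw^{-1}=c^{-1}$. So $w_*s=s$. But $Dw$ carries the Oseledets space of $c$ with exponent θ to the one with exponent $-\theta$, which gives $w_*s=-s$. Hence $s=0$.

This contradicts part 4 of Proposition 1, and proves Theorem D. ∎
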